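\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Non-uniqueness for the 1-D isentropic Euler system]{Non-uniqueness of piecewise smooth and BV solutions with Lax shocks to the one-dimensional isentropic Euler system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the one-dimensional isentropic Euler system with pressure $\rho^\gamma$, for any $\gamma>1$. We construct bounded initial data, away from vacuum, with a continuum of solutions that are classical except for two Lax shocks and hence satisfy every convex entropy inequality. Uniqueness therefore fails in the class of DiPerna and Lions--Perthame--Souganidis. If the initial density may vanish at one point, the data can be taken of class $C^k$ for any given $k$. The solutions then have uniformly bounded variation, and they branch at the first singularity.
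\end{abstract}

\maketitle

\section{Introduction}

Isentropic gas dynamics on the line is one of the few hyperbolic systems for which global solutions are known to exist for arbitrarily large bounded data. This paper is about their uniqueness. The initial-value problem reads
\begin{align}
\partial_t\rho+\partial_x(\rho u)&=0 &&\text{in }(0,T)\times\R,\label{eq:mass}\\
\partial_t(\rho u)+\partial_x(\rho u^2+\rho^\gamma)&=0 &&\text{in }(0,T)\times\R,\label{eq:mom}\\
(\rho,u)(0,\cdot)&=(\rho_{\rm init},u_{\rm init}) &&\text{in }\R,\label{eq:init}
\end{align}
where $\rho\ge0$ is the density and $u$ is the velocity. Throughout, $\gamma>1$ is fixed and $\theta=(\gamma-1)/2$.

An \emph{entropy pair} is a pair $(\mathcal E,\mathcal Q)$ of $C^2$ functions of $\rho>0$ and $u$ such that classical solutions satisfy $\partial_t\mathcal E+\partial_x\mathcal Q=0$. It is \emph{convex} if $\mathcal E$ is convex in $(\rho,\rho u)$, and \emph{weak} if it extends continuously by zero to $\rho=0$.

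\begin{dfn}[Admissible weak solutions]\label{def:adm}
A bounded distributional solution $(\rho,u)$ of \eqref{eq:mass}--\eqref{eq:init} with $\rho\ge0$ is \emph{admissible} if
\[
\int_0^T\!\!\int_\R\bigl(\mathcal E(\rho,u)\partial_t\varphi+\mathcal Q(\rho,u)\partial_x\varphi\bigr)\dd x\dd t+\int_\R\mathcal E(\rho_{\rm init},u_{\rm init})\varphi(0,\cdot)\dd x\ge0
\]
for \emph{every} convex weak entropy pair and all $0\le\varphi\in C_c^\infty([0,T)\times\R)$.
\end{dfn}

Such solutions exist for all bounded data, by the work of DiPerna~\cite{DiP}, Ding--Chen--Luo~\cite{DCL}, Lions--Perthame--Tadmor~\cite{LPT} and Lions--Perthame--Souganidis~\cite{LPS}. Their uniqueness is a long-standing open problem; see the introductions of \cite{BMV,CVY}.

The general uniqueness theory concerns small solutions of strictly hyperbolic systems. For data of small total variation, Glimm's solutions~\cite{Glimm} form a Lipschitz semigroup~\cite{BCP}. They are characterized by Liu's shock condition (Bressan--De~Lellis~\cite{BDL}) or by one strictly convex entropy (Bressan--Guerra~\cite{BG}). For genuinely nonlinear $2\times2$ systems and data of small oscillation, Glimm--Lax~\cite{GL} proved existence. In that setting, Bressan--Marconi--Vaidya~\cite{BMV} proved uniqueness of solutions whose total variation is $O(t^{\alpha-1})$, $\alpha>0$, and Cheng--Faile--Krupa~\cite{CFK} treated Sobolev data.

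In several space dimensions, convex integration gives infinitely many solutions that satisfy the energy inequality~\cite{DLS}. This happens for Riemann data with shocks~\cite{CDK}, for smooth data~\cite{CKMS}, and for contact discontinuities (Krupa--Sz\'ekelyhidi~\cite{KS}, Horimoto~\cite{Hor}). In one dimension, Sever~\cite{Sev} gave counterexamples for specially constructed systems. Chen--Vasseur--Yu~\cite{CVY} found non-unique continuous weak solutions for a class of $2\times2$ systems, with no entropy inequality imposed. The result closest to ours is due to Krupa~\cite{Kru}. He constructs a pressure law for which a Riemann problem of the $p$-system has infinitely many solutions satisfying the energy inequality. In his example, requiring strong traces restores uniqueness.

We show that, for the polytropic law itself, uniqueness is not restored by all the entropy inequalities, by strong traces, or by piecewise smoothness.

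\begin{dfn}[Two-shock solutions]
A weak solution is a \emph{two-shock solution of class $C^k$} on $(t_0,T]$ if there are $C^{k+1}$ curves $x_-(t)<x_+(t)$, $t_0<t\le T$, tending to $0$ as $t\downarrow t_0$, with the following properties. In each of the three regions that they define, $(\rho,u)$ is $C^k$ up to the curves and $\rho>0$. The curve $x_-$ is a Lax $1$-shock and $x_+$ is a Lax $2$-shock.
\end{dfn}

\begin{thm}\label{thm:main}
Let $\gamma>1$ and $k\ge1$. There are initial data, smooth on $\R\setminus\{0\}$, with $\rho_{\rm init},\,1/\rho_{\rm init},\,u_{\rm init}\in L^\infty(\R)$, for which \eqref{eq:mass}--\eqref{eq:init} has a continuum of admissible weak solutions with $T=1$. They are two-shock solutions of class $C^k$ on $(0,1]$, and their densities have a common positive lower bound.
\end{thm}

\begin{thm}\label{thm:BV}
Let $\gamma>1$ and $k\ge1$. There are initial data with $\rho_{\rm init},\,\rho_{\rm init}^\theta,\,u_{\rm init}\in C^k(\R)$, constant near $\pm\infty$, and with $\rho_{\rm init}(x)>0$ for $x\ne0$, for which \eqref{eq:mass}--\eqref{eq:init} has a continuum of admissible weak solutions
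\[
(\rho,u)\in L^\infty(0,2;BV(\R)).
\]
On $[0,1)\times\R$ they coincide and are of class $C^k$. On $(1,2]$ they are two-shock solutions of class $C^k$.
\end{thm}

\begin{rem}
The solutions of Theorem~\ref{thm:main} have total variation $O(1+|\log t|)$ on bounded intervals, and their data can be made constant near $\pm\infty$ as in Section~\ref{sec:BV}. Hence the smallness assumption in \cite[Theorem~1.1]{BMV} cannot be dropped. Restarting the solutions at times $t\downarrow0$ also shows that no $L^1_{\rm loc}$-continuous semigroup on large bounded sets of data contains all piecewise $C^1$ solutions with Lax shocks. In Theorem~\ref{thm:BV}, scaling makes the total variation as small as we like, so small-$BV$ uniqueness does not extend to the vacuum. We make no claim about $BV$ data away from vacuum, or about which solutions are vanishing viscosity limits.
\end{rem}

Our construction resembles the device by which Horimoto~\cite{Hor} solves the jump conditions for an arbitrary pressure law. His fan has a core bounded by two fronts whose speed is a small parameter, while the density jump across them stays fixed. The pressure jump is carried by the kinetic stress of the lighter gas, and the denser gas is disturbed only acoustically. In \cite{Hor} that stress is a Reynolds stress, realized by convex integration. We place the dense gas in the core and produce the stress by a fast inflow of light gas. The slow fronts then become genuine shocks, as in the vanishing pressure limit of Chen--Liu~\cite{CL}, and convex integration is not needed.

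Such fronts reflect sound almost perfectly, so the core is a resonator. A small modulation of the inflow amplifies its lowest mode by parametric resonance. This is repeated on every time scale, so that a perturbation can grow from zero. The passage from instability in similarity variables to non-uniqueness follows the strategy of Jia--\v Sver\'ak~\cite{JS}, Vishik~\cite{Vis} and Albritton--Bru\'e--Colombo~\cite{ABC}. The role of a non-equidistant spectrum is known for vibrating cavities~\cite{DK} and for nonlinear sound in stratified gases~\cite{TY}.

Section~\ref{sec:pre} reduces non-uniqueness to two conditions on a discretely self-similar flow. Section~\ref{sec:proof} constructs such a flow and proves Theorem~\ref{thm:main}. Section~\ref{sec:BV} proves Theorem~\ref{thm:BV}.

\section{Preliminaries}\label{sec:pre}

\subsection{Definitions}
We use the mass coordinate $m$ and put a parameter $\eps>0$ into the pressure:
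\begin{equation}\label{eq:lag}
V_t=u_m,\qquad u_t+p_m=0,\qquad p=p_\eps(V):=\eps^{2\gamma}V^{-\gamma}.
\end{equation}
The sound speed and the Riemann invariants are
\[
\sigma=\sqrt{-p_\eps'(V)}=\frac{c(p)}{\eps},\qquad c(p):=\sqrt\gamma\,p^{\frac{\gamma+1}{2\gamma}},\qquad r_\pm=u\pm\int_V^\infty\sigma\dd V,
\]
and smooth solutions satisfy $(\partial_t\pm\sigma\partial_m)r_\pm=0$. On a simply connected domain, \eqref{eq:lag} says that $(V,u,-p)=(\Phi_{mm},\Phi_{tm},\Phi_{tt})$ for a potential $\Phi$. Thus
\begin{equation}\label{eq:pot}
\Phi_{tt}+p_\eps(\Phi_{mm})=0 ,
\end{equation}
and the Rankine--Hugoniot conditions correspond to $\Phi$ being $C^1$ across the fronts. The usual change of variables
\begin{equation}\label{eq:euler}
x=\Phi_m,\qquad \rho=\eps^{\gamma/\theta}/V
\end{equation}
maps piecewise $C^k$ solutions of \eqref{eq:lag} to piecewise $C^k$ solutions of \eqref{eq:mass}--\eqref{eq:mom}, and Lax shocks to Lax shocks.

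Lax shocks of any strength satisfy all convex entropy inequalities. Indeed, let $\mathbf U(\tau)$ be the $1$-shock curve through a left state $\mathbf U_0=\mathbf U(0)$, in conserved variables, and let $\varsigma(\tau)$ be the shock speed. Lax's identity~\cite{Lax} reads
\[
[\mathcal Q]-\varsigma[\mathcal E]=\int_0^\tau\varsigma'\,\bigl(\mathcal E(\mathbf U_0)-\mathcal E(\mathbf U)-D\mathcal E(\mathbf U)(\mathbf U_0-\mathbf U)\bigr)\dd\tau'.
\]
For the polytropic law $\varsigma'<0$ along the whole curve, so the right-hand side is non-positive. The case of $2$-shocks follows by reflection. A single point is removable for bounded solutions, and hence bounded two-shock solutions that attain their data in $L^1_{\rm loc}$ are admissible.

Fix $\mu\ge0$. We shall take $\mu=0$ for Theorem~\ref{thm:main} and $\mu>0$ for Theorem~\ref{thm:BV}. Put
\[
\lambda=e^{2\pi},\qquad b=1+(1+\theta)\mu .
\]
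A function has \emph{degree} $d$ if $f(\lambda t,\lambda^bm)=\lambda^df(t,m)$. Equation \eqref{eq:pot} is invariant under the \emph{rescaling}
\[
\Phi^\sharp(t,m)=\lambda^{-2-\gamma\mu}\,\Phi(\lambda t,\lambda^bm).
\]
If $\Phi^\sharp=\Phi$, then $V,u,p$ have degrees $-\mu,\theta\mu,\gamma\mu$.

\begin{dfn}[Reference flow]\label{def:ref}
A \emph{reference flow} is a function $\bar\Phi\in C^1((0,\infty)\times\R)$ together with smooth curves $\bar M_-(t)<0<\bar M_+(t)$ of degree $b$ such that:
\begin{enumerate}
\item[(i)] In the regions $m<\bar M_-$, $\bar M_-<m<\bar M_+$ and $m>\bar M_+$, the function $\bar\Phi$ equals $\Phi^-$, $\Phi^c$ and $\Phi^+$, respectively. Each of these is a smooth solution of \eqref{eq:pot} of degree $2+\gamma\mu$ with $V>0$. It is defined in a scale-invariant neighborhood of the closure of its region minus the origin.
\item[(ii)] The corresponding sound speeds $\sigma^-,\bar\sigma,\sigma^+$ satisfy the Lax inequalities $\sigma^\pm<\pm\bar M_\pm'<\bar\sigma$ on $m=\bar M_\pm$.
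\end{enumerate}
We call $\bar I_t=[\bar M_-(t),\bar M_+(t)]$ the \emph{core}.
\end{dfn}

\begin{dfn}[Perturbed flow]\label{def:pert}
A \emph{perturbed flow} on a time interval is a $C^1$ function $\Phi$ together with smooth curves $M_\pm$ near $\bar M_\pm$ such that $\Phi=\Phi^\pm$ for $\pm(m-M_\pm)\ge0$, and $\Phi$ is a smooth solution of \eqref{eq:pot} for $M_-\le m\le M_+$. In the latter region we put $N=\Phi-\Phi^c$ and $w_\pm=r_\pm-\bar r_\pm$, where $\bar r_\pm$ belong to $\Phi^c$. We also put
\[
D_j(t)=\|N(t)\|_{C^{j+2}}+\|N_t(t)\|_{C^{j+1}}+\sum_\pm|M_\pm(t)-\bar M_\pm(t)|.
\]
\end{dfn}

The linearized problem will turn out to be
\begin{equation}\label{eq:lin}
N_{tt}=\bar\sigma^2N_{mm}\ \text{ in }\bar I_t,\qquad N=0\ \text{ on }\partial\bar I_t .
\end{equation}
Its boundary is time-like, so it is well posed for $Y=(N,N_t)$ in the space $\cH_t=H^1_0(\bar I_t)\times L^2(\bar I_t)$, with norm
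\[
\|Y\|^2=\int_{\bar I_t}(N_m^2+\bar\sigma^{-2}N_t^2)\dd m .
\]
The \emph{period map} $\cP:\cH_1\to\cH_1$ solves \eqref{eq:lin} on $[1,\lambda]$ and then rescales.

We use two classical facts about smooth solutions.

\begin{prop}[see \cite{LY,Met}]\label{prop:classical}
\leavevmode
\begin{enumerate}
\item[(a)] Consider a uniformly strictly hyperbolic $2\times2$ system
\[
W_s+\mathbb A(s,y,\eps W)W_y=f(s,y,\eps W),\qquad W(0,\cdot)=W_0 .
\]
Suppose that $\mathbb A,f,W_0$ and all their derivatives are bounded uniformly in $\eps$ when the last argument is near $0$. Given $s_0$, for small $\eps$ there is a unique smooth solution for $|s|\le s_0$. It is bounded uniformly in $\eps$, and so is each of its derivatives. By finite propagation speed, the statement is local in $y$.
\item[(b)] Small data $(N,N_t)(1)$ that are smooth and compactly supported in the interior of $\bar I_1$, with $M_\pm(1)=\bar M_\pm(1)$, generate a perturbed flow. A perturbed flow can be continued, uniquely and with continuous dependence on its data, as long as $D_1$ stays below a fixed constant after rescaling to $1\le t\le\lambda$.
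\end{enumerate}
\end{prop}

Part (b) is the local existence and continuation theorem for shock fronts. It applies because the states ahead of the fronts are prescribed, one characteristic enters the core at each front, and the Hugoniot relation can be solved for the corresponding Riemann invariant. Indeed, its linearization in the inner state is $(M'+\sigma)^2\delta r_-=(M'-\sigma)^2\delta r_+$.

\subsection{Sufficient condition for non-uniqueness}
Fix a reference flow and an integer $k\ge1$. Our first condition limits the focusing of characteristics over one period.
\begin{enumerate}
\item[(H)] There are $C_0\ge1$ and smooth functions $H_\pm$ on $\{1\le t\le\lambda,\ m\in\bar I_t\}$ such that $H_+=H_-$ on the fronts and, on this set,
\[
|H_\pm|\le1,\qquad\bigl|\partial_t\log\bar\sigma-(\partial_t\pm\bar\sigma\partial_m)H_\pm\bigr|\le C_0,\qquad\max\bar\sigma\le C_0\min\bar\sigma .
\]
\end{enumerate}
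Given a perturbed flow, pull $N(t,\cdot)$ back to $\bar I_t$ by the affine map, and subtract the affine function of $m$ with the same boundary values. Call the result $\widetilde N$, and set
\[
Y(t)=(\widetilde N,\widetilde N_t)(t)\in\cH_t,\qquad R(t)=\max_\pm\|\partial_m^kw_\pm(t)\|_{L^\infty}.
\]
In this subsection, $C$ and the $O$-symbols may depend on the reference flow and on $k$. The point of the next lemma is that $C_*$ depends on much less.

\begin{lem}[One period]\label{lem:period}
Assume {\rm(H)}. There is $C_*$, depending only on $C_0,k,b$, with the following property. A perturbed flow with $D_k(1)$ sufficiently small exists up to $t=\lambda$ and satisfies
\begin{gather}
D_k(t)\le CD_k(1),\qquad C^{-1}D_k(t)\le R(t)+\|Y(t)\|\le CD_k(t),\label{eq:equiv}\\
\|Y^\sharp(1)-\cP Y(1)\|\le CD_k(1)^2,\label{eq:low}\\
R^\sharp(1)\le C_*R(1)+C\|Y(1)\|.\label{eq:high}
\end{gather}
\end{lem}

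\begin{proof}
We work on an interval $[1,t_1]\subset[1,\lambda]$ on which $D_k$ is small. Suprema are taken over this interval, and $e=D_{k-1}+D_k^2$.

\textbf{The low norm.}
With $f,f_\pm$ smooth in $(t,m,N_{mm})$, we have
\begin{equation}\label{eq:N}
N_{tt}=\bar\sigma^2N_{mm}+fN_{mm}^2,\qquad w_\pm=N_{tm}\mp\bar\sigma N_{mm}+f_\pm N_{mm}^2 .
\end{equation}
So for $j\le k$, all space-time derivatives of $N$ of order at most $j+2$ are $O(D_j)$. Since $M_\pm'=-[u]/[V]$, the derivatives of $M_\pm-\bar M_\pm$ of order at most $j+1$ are $O(D_j)$ as well.

The function $\Phi^\pm-\Phi^c$ is $(m-\bar M_\pm)^2$ times a smooth function that does not vanish near the front. On $m=M_\pm$ it has the same value and gradient as $N$. Hence, on $m=M_\pm$,
\begin{equation}\label{eq:bc}
\begin{gathered}
N=(M_\pm-\bar M_\pm)^2g_\pm,\qquad N_t+\bar M_\pm'N_m=(M_\pm-\bar M_\pm)^2\tilde g_\pm,\\
|M_\pm-\bar M_\pm|\le C|N_m|,
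\end{gathered}
\end{equation}
with $g_\pm,\tilde g_\pm$ smooth in $(t,M_\pm)$. The affine map in the definition of $\widetilde N$ is $O(D_1)$-close to the identity in $C^2_{t,m}$, and the subtracted function is $O(D_1^2)$ in $C^2_{t,m}$. Therefore $\widetilde N$ solves \eqref{eq:lin} with a source that is $O(D_1^2)$ in $L^\infty$. If $Y_{\rm lin}$ is the solution of \eqref{eq:lin} with datum $Y(1)$, the energy estimate gives
\begin{equation}\label{eq:duhamel}
\|Y(t)-Y_{\rm lin}(t)\|\le C\sup D_k^2 .
\end{equation}

By \eqref{eq:N}, $D_k\le C(R+e)$. The $L^2$ norms of $N$ and $N_t$ are $O(\|Y\|+D_k^2)$. Interpolation and the last inequality in \eqref{eq:bc} then show that, for any $\delta'>0$,
\begin{equation}\label{eq:interp}
e\le\delta'R+C_{\delta'}\|Y\|,
\end{equation}
provided that $D_k$ is small in terms of $\delta'$. This proves the second part of \eqref{eq:equiv}.

\textbf{The highest derivatives.}
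Let $X_\pm=\partial_t\pm\sigma\partial_m$ and $\bar X_\pm=\partial_t\pm\bar\sigma\partial_m$. Then $X_\pm w_\pm=\mp(\sigma-\bar\sigma)\partial_m\bar r_\pm$. Regard $\sigma$ as a function of $r_+-r_-$, with derivative $\sigma'$. The equations for $\bar r_\pm$ give
\[
2\bar\sigma'\partial_m\bar r_\pm=\pm\bar\sigma_m-\partial_t\log\bar\sigma,\qquad\pm\bar\sigma_m=(\bar X_\pm-\partial_t)\log\bar\sigma .
\]
Differentiating $k$ times, we obtain
\[
X_\pm\partial_m^kw_\pm+\Bigl[\bigl(k+\tfrac12\bigr)\bar X_\pm\log\bar\sigma-(k+1)\partial_t\log\bar\sigma\Bigr]\partial_m^kw_\pm
=\bar\sigma'\,\partial_m\bar r_\pm\,\partial_m^kw_\mp+O(e).
\]
The coupling term can be removed, because
\[
X_\pm\partial_m^{k-1}w_\mp=\pm2\bar\sigma\,\partial_m^kw_\mp+O(e).
\]
Extend $H_\pm$ smoothly across the fronts. For suitable smooth functions $\Gamma_\pm(t,m)$, the quantities
\[
W_\pm=\Bigl(\frac{\bar\sigma}{\min\bar\sigma}\Bigr)^{k+\frac12}e^{-(k+1)H_\pm}\,\partial_m^kw_\pm+\Gamma_\pm\,\partial_m^{k-1}w_\mp
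\]
then satisfy, by (H),
\begin{equation}\label{eq:ray}
|X_\pm W_\pm|\le(k+1)C_0|W_\pm|+Ce .
\end{equation}

Next, \eqref{eq:N} implies that for $0\le i\le k+2$,
\[
2\bar\sigma\,\partial_t^i\partial_m^{k+2-i}N=\bar\sigma^i\partial_m^kw_--(-\bar\sigma)^i\partial_m^kw_++O(e).
\]
Differentiate the second identity in \eqref{eq:bc} $k+1$ times along the front. This gives
\[
(\bar M_\pm'+\bar\sigma)^{k+2}\partial_m^kw_-=(\bar M_\pm'-\bar\sigma)^{k+2}\partial_m^kw_++O(e)\qquad\text{on }m=M_\pm .
\]
Since $\pm\bar M_\pm'>0$ and $H_+=H_-$ on the reference fronts, it follows that
\begin{equation}\label{eq:reflect}
|W_\mp|\le|W_\pm|+Ce\qquad\text{on }m=M_\pm .
\end{equation}
Follow a characteristic backward to $t=1$, changing family at each front. There are at most $C$ reflections, so \eqref{eq:ray} and \eqref{eq:reflect} yield
\begin{equation}\label{eq:R}
\sup R\le C_*'R(1)+C\sup e,
\end{equation}
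where $C_*'$ depends only on $C_0$ and $k$.

\textbf{Conclusion.}
Insert \eqref{eq:interp} with a small $\delta'$ into \eqref{eq:R}, and use \eqref{eq:duhamel}. If $\sup D_k$ is small enough, we get
\[
\sup R\le2C_*'R(1)+C\|Y(1)\|,\qquad\sup D_k\le CD_k(1).
\]
By continuity and Proposition~\ref{prop:classical}(b), we may take $t_1=\lambda$. Rescaling gives \eqref{eq:low} and \eqref{eq:high}, with $C_*=2\lambda^{kb}C_*'$.
\end{proof}

The second condition is that $\cP$ expands one direction much more than all the others.

\begin{prop}\label{prop:suff}
Assume {\rm(H)}. Let $z:\cH_1\to\mathbb C$ be bounded and real-linear, and let $C_1\ge0$, $L=2+2C_1$ and $\Lambda\ge4\max\{C_0,C_*\}$. Suppose that for all $Y\in\cH_1$,
\begin{equation}\label{eq:hyp}
\begin{aligned}
|\re z(\cP Y)-\Lambda\re z(Y)|&\le\|Y\|/(2L),\\
|\im z(\cP Y)|&\le|\im z(Y)|+\|Y\|/(2L),\\
\|\cP Y\|&\le C_0\|Y\|+C_1|z(Y)|.
\end{aligned}
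\end{equation}
Suppose also that some $Y_*$ satisfies $|\im z(Y_*)|<\re z(Y_*)$ and $\|Y_*\|<2\re z(Y_*)$.

Then there is a continuum of distinct flows $\Phi_s$, $0<s\le\delta$, on $(0,1]$. They are as in Definition~\ref{def:pert}, except that they are only $C^{k+1}$ between the fronts and the fronts are only $C^k$. Their fronts are Lax shocks. For every $j\ge1$, the restriction of $\Phi_s$ to $[\lambda^{-j},\lambda^{1-j}]$, rescaled to $[1,\lambda]$, satisfies $D_{k-1}\le C2^{-j}s$.
\end{prop}

\begin{proof}
By density we may take $Y_*$ smooth and compactly supported in the interior of $\bar I_1$. Consider the perturbed flow with datum $\tau Y_*$, where $\tau>0$ is small. Let $Y_n,R_n$ be the values of $Y,R$ at $t=1$ after $n$ rescalings, and put $s_n=\re z(Y_n)$. Choose $L'$ so large that
\begin{equation}\label{eq:cone}
|\im z(Y_n)|\le s_n,\qquad\|Y_n\|\le Ls_n,\qquad R_n\le L's_n
\end{equation}
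holds for $n=0$, and $L'\ge CL$ for the constant $C$ in \eqref{eq:high}.

Suppose that \eqref{eq:cone} holds for some $n$ and that $s_n\le\delta$, with $\delta$ small. Lemma~\ref{lem:period} applies, and the error in \eqref{eq:low} is $O(\delta s_n)$. By \eqref{eq:hyp},
\begin{gather*}
|s_{n+1}-\Lambda s_n|\le s_n,\qquad|\im z(Y_{n+1})|\le2s_n,\\
\|Y_{n+1}\|\le(C_0L+2C_1+1)s_n\le\tfrac\Lambda2Ls_n,\qquad R_{n+1}\le(C_*+1)L's_n\le\tfrac\Lambda2L's_n .
\end{gather*}
Thus $s_{n+1}\ge\frac\Lambda2s_n\ge2s_n$, and \eqref{eq:cone} holds for $n+1$.

Fix $s\in(0,\delta]$ and $n$. The number $s_n$ depends continuously on $\tau$ and tends to $0$ with $\tau$. Increasing $\tau$, we reach a first value at which $s_n=s$, and then $s_{n-j}\le2^{-j}s$ for $j\le n$. Rescale this flow $n$ times, so that it lives on $[\lambda^{-n},1]$. By \eqref{eq:equiv} and \eqref{eq:cone}, it satisfies $D_k\le C2^{-j}s$ on the rescaled period $[\lambda^{-j},\lambda^{1-j}]$ for each $j\le n$. The Arzel\`a--Ascoli theorem gives a limit $\Phi_s$ along a subsequence $n\to\infty$. It has the stated regularity and bounds, and the Lax inequalities persist because $\delta$ is small. Finally, $\re z(Y(1))=s$ for $\Phi_s$, so these flows are distinct.
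\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We construct, for any $\mu\ge0$, a reference flow to which Proposition~\ref{prop:suff} applies. We first write down its formal limit as $\eps\to0$, in which the core moves as a rigid body.

Let $a=\theta\mu/b\in[0,1)$, let $\kappa>0$ be small, and put
\[
u_0(m)=-\operatorname{sgn}(m)|m|^a,\qquad M^0_\pm(t)=t^b(\pm1+\kappa\sin\log t),\qquad I_t=[M^0_-,M^0_+].
\]
Let $U(t)$ be the mean of $u_0$ over $I_t$. Let $P(t,\cdot)$ be the affine function that equals the ram pressure of the inflow at the end points:
\begin{equation}\label{eq:ram}
P(t,M^0_\pm)=(M^0_\pm)'\,\bigl(U-u_0(M^0_\pm)\bigr).
\end{equation}
Differentiating $|I_t|\,U=\int_{I_t}u_0\dd m$ gives $P_m=-U'$. For $\kappa=0$ we have $U=0$ and $P=bt^{\gamma\mu}$. So for small $\kappa$ we have $\pm(M^0_\pm)'>0$ and $\pm(U-u_0(M_\pm^0))>0$, and $P>0$ for $|m|\le3t^b$. Let $T^0(m)$ be the inverse of $M^0_\pm$ for $\pm m>0$, and put
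\[
V^0(t,m)=\frac{U(T^0)-u_0(m)}{(M^0_\pm)'(T^0)}+(t-T^0)\,u_0'(m),\qquad T^0=T^0(m).
\]
Then $V^0_t=u_0'\le0$, and $V^0>0$ for $t\le T^0(m)$.

Set $c_0=c(P)$ and $A_0=c_0^{-2}$. The acoustic modes of the core are defined by
\[
-c_0^2\,\partial_m^2\phi_j=\omega_j^2\phi_j,\qquad\phi_j|_{\partial I_t}=0,\qquad\int_{I_t}A_0\phi_j^2\dd m=1 ,
\]
where $0<\omega_1<\omega_2<\cdots$ and $\partial_m\phi_j(t,M^0_-)>0$. They are smooth in $t$. Let $\psi$ solve $-c_0^2\psi_{mm}=4\omega_1^2\psi$ with $\psi=1$ and $\psi_m=0$ at $m=M^0_-$. We continue $\phi_j$ and $\psi$ to $|m|\le3t^b$ by their differential equations, and write $\ell(t)=\int_{I_t}c_0^{-1}\dd m$.

\begin{lem}[Non-resonance]\label{lem:nonres}
For small $\kappa>0$ there is a non-trivial compact interval $J\subset(1,\lambda)$ on which:
\begin{enumerate}
\item[(i)] $2\omega_1\ell\notin\pi\mathbb Z$;
\item[(ii)] $\omega_j-\omega_i\ne2\omega_1$ for all $i,j$;
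\item[(iii)] $\int_{I_t}A_0P^{-1}\psi\phi_1^2\dd m<0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\kappa=0$, the integral in (iii) is a positive multiple of
\[
\int_0^1\cos(2\pi y)\sin^2(\pi y)\dd y=-\tfrac14 .
\]
So (iii) holds on $[1,\lambda]$ for small $\kappa$. For $\kappa>0$, the function $U$ vanishes exactly where $\sin\log t=0$. We can therefore choose $J$ on which $P_m=-U'\ne0$.

The substitution $y=\int c_0^{-1}\dd m$, $\phi=c_0^{1/2}f$ gives the Dirichlet problem $-f_{yy}+Qf=\omega^2f$ on an interval of length $\ell$, where
\[
Q=\tfrac14(\partial_mc_0)^2-\tfrac12c_0\,\partial_m^2c_0=\frac{\nu(2-\nu)}4\Bigl(\frac{c_0P_m}{P}\Bigr)^2,\qquad\nu=\frac{\gamma+1}{2\gamma}.
\]
Fix $t\in J$ and put $Q_*=\ell^2\min Q$. Since $P_m=O(\kappa)$ is independent of $m$, we have $0<Q_*\le\ell^2Q\le2Q_*\le1$ for small $\kappa$. By the min-max principle, $\omega_j\ell=j\pi+\delta_j$ with
\[
0<\delta_j\le\frac{Q_*}{j\pi}\le\frac1{2\pi},\qquad\delta_1\ge\frac{Q_*}{2\pi+\delta_1}\ge\frac{Q_*}7 .
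\]
This gives (i). The equality $\omega_j-\omega_i=2\omega_1$ would force $j=i+2$ and $\delta_j>2\delta_1$. That is impossible, because $\delta_j\le Q_*/(3\pi)$ for $j\ge3$.
\end{proof}

We fix $\kappa$, $J$, and a non-zero smooth function $\chi\ge0$ supported in the interior of $J$. Extend $\chi$ to $t>0$ with degree $\gamma\mu$. Put $\vartheta_j(t)=\int_1^t\omega_j$ and $\vartheta=\vartheta_1$. From now on
\[
\eps\in\bigl\{\vartheta(\lambda)/(2\pi n):n\in\mathbb N\bigr\}.
\]
Since $\omega_1$ has degree $-1$, the function $e^{i\vartheta/\eps}$ has degree $0$.

The strength of the modulation is a parameter $K>0$. Below, the $O$-symbols are uniform in $\eps$ but may depend on $K$. We write $f=\cO(\eps^j)$ if every derivative $(\eps\partial_t)^i\partial_m^lf$ is $O(\eps^j)$ for $1\le t\le\lambda$ and $|m|\le2t^b$.

\begin{lem}[Construction of the reference flow]\label{lem:ref}
For every $K$ and all small $\eps$, there is a reference flow whose fronts and inner pressure satisfy
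\begin{equation}\label{eq:pbar}
\bar M_\pm=M^0_\pm+\cO(\eps^2),\qquad\bar p=P+\eps K\chi\psi\sin(2\vartheta/\eps)+\cO(\eps^2).
\end{equation}
\end{lem}

\begin{proof}
We build the flow from the inside out.

\textbf{The core.}
With $p=P+\eps q$, $u=U+\eps^2v$ and $\tau=t/\eps$, the system \eqref{eq:lag} becomes
\[
q_m+v_\tau=0,\qquad v_m+c(P+\eps q)^{-2}(P_t+q_\tau)=0 .
\]
This is strictly hyperbolic with $m$ as the evolution variable. It is satisfied up to $\cO(\eps)$ by
\[
q_0=K\chi\psi\sin\frac{2\vartheta}\eps,\qquad v_0=-\int_0^mA_0P_t\dd m'+\frac{K\chi\psi_m}{2\omega_1}\cos\frac{2\vartheta}\eps .
\]
Prescribe $(q,v)=(q_0,v_0)$ on $m=0$, and apply Proposition~\ref{prop:classical}(a) to $(q-q_0,v-v_0)/\eps$. Domains of dependence have length $O(\eps)$ in $t$, so we obtain a solution $(\bar p,\bar u)$ near $\{1\le t\le\lambda,\ |m|\le2t^b\}$. The data have degrees $\gamma\mu$ and $\theta\mu$. By uniqueness, the solution extends to all $t>0$ with these degrees. It satisfies the second formula in \eqref{eq:pbar}, and $\bar u=U+\cO(\eps^2)$ and $\bar V=\cO(\eps^2)$.

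\textbf{The fronts.}
Let
\[
F(t,m)=\int_0^m(\bar u-u_0)\dd m'-\int_0^t\bar p(t',0)\dd t',
\]
so that $F_m=\bar u-u_0$ and $F_t=-\bar p$. Define $F^0$ in the same way from $(U,P)$. Then $F-F^0=\cO(\eps^2)$. For the time integral this follows by integrating $\eps q_0(t',0)$ by parts on each period and summing a geometric series.

By \eqref{eq:ram}, $F^0(t,M^0_\pm(t))$ is constant. It has positive degree, so it vanishes. Since $F^0_m\ne0$ there, the implicit function theorem gives curves $\bar M_\pm=M^0_\pm+\cO(\eps^2)$ of degree $b$ on which $F=0$. On these curves,
\begin{equation}\label{eq:front}
\bar M_\pm'(\bar u-u_0)=\bar p,\qquad\bar M_\pm'=(M^0_\pm)'+\cO(\eps).
\end{equation}

\textbf{The inflow.}
By \eqref{eq:front}, the Rankine--Hugoniot conditions for the outer state $(V,u)$ on the fronts are
\[
u=u_0+\frac{p_\eps(V)}{\bar M_\pm'},\qquad V=\bar V+\frac{\bar u-u_0}{\bar M_\pm'}-\frac{p_\eps(V)}{(\bar M_\pm')^2}.
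\]
They have a unique solution near $(V^0,u_0)$, and it satisfies $V=V^0+\cO(\eps)$ and $u=u_0+\cO(\eps^{2\gamma})$. Put
\[
V=V^0+\eps\tilde V,\qquad u=u_0+\eps^{\gamma+1}\tilde u,\qquad y=m/\eps .
\]
Then \eqref{eq:lag} becomes
\begin{equation}\label{eq:outer}
\tilde V_t=\eps^{\gamma-1}\tilde u_y,\qquad\tilde u_t=\eps^{\gamma-1}g\,(\tilde V_y+V^0_m),\qquad g=\gamma V^{-\gamma-1}.
\end{equation}
Let $\bar T$ be the inverse of $\bar M_\pm$. The Cauchy data lie on the curves $t=\bar T(\eps y)$, which have slope $O(\eps)$. They are bounded with all their $y$-derivatives, because $2\gamma\ge\gamma+1$. The system is symmetrized by $\operatorname{diag}(g,1)$, and its coefficients depend on the unknown only through $\eps\tilde V$. After the curves are flattened, the usual energy estimates are therefore uniform in $\eps$, and the conclusion of Proposition~\ref{prop:classical}(a) holds. We obtain a solution for $|m|$ near $[1,\lambda^b]$ and $-\bar T\le t\le(1+\delta'')\bar T$, with some $\delta''>0$. The functions $\tilde V,\tilde u$ and their $y$-derivatives are bounded uniformly in $\eps$. By uniqueness, the solution extends to all $m\ne0$ with the correct degrees.

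The three pieces form a weak solution, which has a $C^1$ potential $\bar\Phi$. The difference $\bar\Phi^\sharp-\bar\Phi$ is affine. The functions $1,t,m$ have degrees less than $2+\gamma\mu$, so adding an affine function to $\bar\Phi$ makes this difference zero. Finally, for $1\le t\le\lambda$ the sound speed is of order $\eps^\gamma$ ahead of the fronts and of order $1/\eps$ behind them. Hence the Lax inequalities hold.
\end{proof}

Write $\bar c=c(\bar p)=\eps\bar\sigma$ and $A=\bar c^{\,-2}$, and put
\[
B=-\frac{\gamma+1}{\gamma}\,\frac{\chi\psi}{P},\qquad G=2\omega_1B\cos\frac{2\vartheta}\eps .
\]
By \eqref{eq:pbar},
\begin{equation}\label{eq:A}
\frac A{A_0}=1+\eps KB\sin\frac{2\vartheta}\eps+\cO(\eps^2),\qquad\partial_t\log A=\partial_t\log A_0+KG+O(\eps).
\end{equation}
The large term $KG$ averages out along reflected characteristics.

\begin{lem}[Averaging along characteristics]\label{lem:S}
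There are smooth functions $h_\pm(t,m)$, independent of $K,\eps$ and supported in $t\in J$, and functions $S_\pm=\re(h_\pm e^{2i\vartheta/\eps})+\cO(\eps^2)$ such that, for $1\le t\le\lambda$,
\begin{equation}\label{eq:S}
(\eps\partial_t\pm\bar c\,\partial_m)S_\pm=G+O(\eps)\ \text{ in }\bar I_t,\qquad S_+=S_-\ \text{ on }\partial\bar I_t .
\end{equation}
For small $\eps$, condition {\rm(H)} holds with $C_0$ independent of $K$ and $\eps$.
\end{lem}

\begin{proof}
For each $t\in J$, consider
\[
(2i\omega_1\pm c_0\partial_m)h_\pm=2\omega_1B,\qquad h_+=h_-\ \text{ on }\partial I_t .
\]
The homogeneous problem has a non-zero solution only if $e^{4i\omega_1\ell}=1$, which Lemma~\ref{lem:nonres}(i) excludes. So there is a unique solution. It is smooth in $(t,m)$ and vanishes when $\chi(t)=0$. Compose $\re(h_\pm e^{2i\vartheta/\eps})$ with the affine map $\bar I_t\to I_t$, which is the identity up to $\cO(\eps^2)$. This gives $S_\pm$.

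Now take $H_\pm=-\eps KS_\pm/2$. Since $\partial_t\log\bar\sigma=-\frac12\partial_t\log A$, we get from \eqref{eq:A} and \eqref{eq:S}
\[
\partial_t\log\bar\sigma-(\partial_t\pm\bar\sigma\partial_m)H_\pm=-\tfrac12\partial_t\log A_0+O(\eps).
\]
Also $H_\pm=O(\eps)$ and $\eps\bar\sigma=c_0+O(\eps)$. This proves (H).
\end{proof}

On the lowest mode, the modulation does not average out. For a solution $N$ of \eqref{eq:lin}, set
\[
\xi=N_m,\qquad\eta=\eps N_t,\qquad z_j(t)=\int_{\bar I_t}A_0\phi_j\,(\eta+i\omega_jN)\dd m .
\]
For the datum $Y=(N,N_t)(1)$, define $z(Y)=z_1(1)$.

\begin{lem}[Parametric resonance]\label{lem:res}
There are positive constants $C_0,c_1,\beta_0$ independent of $K$, and for each $K$ a constant $C_1$, such that
\begin{align}
z(\cP Y)&=c_1\bigl(e^{K\beta_0}\re z(Y)+ie^{-K\beta_0}\im z(Y)\bigr)+o(1),\label{eq:gain}\\
\|\cP Y\|&\le C_0+C_1|z(Y)|+o(1)\label{eq:rest}
\end{align}
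as $\eps\to0$, uniformly for $\|Y\|=1$.
\end{lem}

\begin{proof}
It suffices to consider an arbitrary sequence $\eps\to0$ with data $\|Y\|=1$, and to prove both statements along a subsequence. By density, the data may be taken smooth and compactly supported. Problem \eqref{eq:lin} gives
\[
\eps\xi_t=\eta_m,\qquad\eps A\eta_t=\xi_m,\qquad\eta=-\eps\bar M_\pm'\xi\ \text{ on }m=\bar M_\pm .
\]
Let $\xi_\pm(t)$ be the boundary values of $\xi$. The energy $E=\int_{\bar I_t}(\xi^2+A\eta^2)\dd m$ satisfies $E(1)=1$ and
\begin{equation}\label{eq:energy}
E'+\sum_\pm|\bar M_\pm'|\bigl(1-\eps^2A(\bar M_\pm')^2\bigr)\xi_\pm^2=\int_{\bar I_t}(\partial_t\log A)\,A\eta^2\dd m .
\end{equation}
Hence $\sup E$ and $\int_1^\lambda\xi_\pm^2\dd t$ are $O(1)$.

\textbf{Verification of \eqref{eq:gain}.}
Differentiate $z_j$ and integrate twice by parts in the term $\eps^{-1}\int(A_0/A)\phi_jN_{mm}$. On $\partial\bar I_t$ we have $N=0$ and $\phi_j=O(\eps^2)$. Using \eqref{eq:A}, we find
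\begin{equation}\label{eq:zj}
\begin{split}
z_j'-\frac{i\omega_j}\eps z_j={}&\int(A_0\phi_j)_t(\eta+i\omega_jN)\dd m+i\omega_j'\int A_0\phi_jN\dd m\\
&-K\sin\frac{2\vartheta}\eps\int(B\phi_j)_{mm}N\dd m+O\bigl(\eps(1+|\xi_+|+|\xi_-|)\bigr).
\end{split}
\end{equation}
So each $e^{-i\vartheta_j/\eps}z_j$ is bounded in $H^1(1,\lambda)$. Along a diagonal subsequence, it converges uniformly to some $\zeta_j$.

The eigenfunction expansion of a smooth function of $(t,m)$ converges in $L^2(I_t)$ uniformly in $t$, and $I_t$ and $\bar I_t$ differ by a set of measure $O(\eps^2)$. In an integral against a fixed smooth function, we may therefore replace $\eta$ and $N$ by
\begin{equation}\label{eq:trunc}
\sum_{j\le n}(\re z_j)\phi_j\qquad\text{and}\qquad\sum_{j\le n}\omega_j^{-1}(\im z_j)\phi_j .
\end{equation}
The error tends to zero uniformly in $t$ when first $\eps\to0$ and then $n\to\infty$.

Make this replacement in the equation \eqref{eq:zj} for $z_1$, multiplied by $e^{-i\vartheta/\eps}$. Every term with a non-stationary phase tends weakly to zero. In the first line, only the multiple of $z_1$ survives. Its coefficient is the real function
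\[
d(t)=\int_{I_t}(A_0\phi_1)_t\phi_1\dd m+\frac{\omega_1'}{2\omega_1}.
\]
The term with $K$ is supported in $J$, where $\omega_j\ne3\omega_1$ by Lemma~\ref{lem:nonres}(ii). So only its part with $\bar z_1$ survives. We have $\int(B\phi_1)_{mm}\phi_1=-\omega_1^2\int A_0B\phi_1^2$, and $e^{-i\vartheta/\eps}\sin(2\vartheta/\eps)\im z_1$ tends weakly to $\bar\zeta_1/4$. Thus
\begin{equation}\label{eq:zeta}
\zeta_1'=d\,\zeta_1+K\beta\,\bar\zeta_1,\qquad\beta(t)=\frac{\omega_1}4\int_{I_t}A_0B\phi_1^2\dd m .
\end{equation}
By Lemma~\ref{lem:nonres}(iii), $\beta_0:=\int_1^\lambda\beta\dd t>0$. The real and imaginary parts of \eqref{eq:zeta} decouple. Moreover $e^{i\vartheta(\lambda)/\eps}=1$, and $z(\cP Y)$ equals $z_1(\lambda)$ times a fixed power of $\lambda$. This proves \eqref{eq:gain}.

\textbf{Verification of \eqref{eq:rest}.}
In view of \eqref{eq:A} and \eqref{eq:energy}, we must estimate
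\[
\mathcal W(t)=\int_1^t\!\!\int GA\eta^2\dd m\dd t'.
\]
Let $e_\pm=\frac12(\xi\mp\eta/\bar c)^2$ and $e_0=A\eta^2-\xi^2$, so that $2A\eta^2=e_++e_-+e_0$. Direct calculation gives
\begin{align}
\eps\partial_te_\pm\pm\partial_m(\bar c\,e_\pm)&=\mp\tfrac12\bar c_m\,e_0+O(\eps)(e_++e_-),\label{eq:epm}\\
e_0&=\eps\partial_t(AN\eta)-\partial_m(N\xi)-\eps A_tN\eta .\label{eq:null}
\end{align}
Multiply \eqref{eq:epm} by $S_\pm$, add, and integrate. On the fronts $S_+=S_-$ and $e_+-e_-=O(\eps\xi^2)$, so all boundary terms are $O(\eps)$. By \eqref{eq:S},
\[
\iint G(e_++e_-)=\frac12\iint(S_+-S_-)\,\bar c_m\,e_0+O(\eps).
\]
Therefore $\mathcal W=\iint Ze_0+O(\eps)$ with $Z=\re(Z_0e^{2i\vartheta/\eps})$, where
\[
Z_0=\omega_1B+\tfrac14(h_+-h_-)\,\partial_mc_0
\]
is smooth and supported in $t\in J$. By \eqref{eq:null} and the boundary condition $N=0$,
\begin{equation}\label{eq:W}
\mathcal W(t)=\int_1^t\!\!\int N\,(Z_m\xi-\eps Z_tA_0\eta)\dd m\dd t'+O(\eps).
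\end{equation}

The functions $N(t)$, extended by zero, lie in a compact subset of $L^2(\R)$. So the factor $N$ in \eqref{eq:W} may be replaced as in \eqref{eq:trunc}. What remains are integrals of $\eta$ and, after an integration by parts, of $N$ against fixed smooth functions. We make the replacement in those as well. The result is a finite sum of oscillatory integrals over $J\cap[1,t]$, with uniformly convergent amplitudes and phases $(\pm2\vartheta\pm\vartheta_i\pm\vartheta_j)/\eps$. By Lemma~\ref{lem:nonres}(ii), these phases can be stationary only if $i=j=1$. Since $\mathcal W$ is Lipschitz uniformly in $\eps$, we conclude from this and \eqref{eq:zeta} that
\[
\limsup_{\eps\to0}\sup_t|\mathcal W(t)|\le C\sup_t|\zeta_1|^2\le C(K)\,|\zeta_1(1)|^2 .
\]
Now \eqref{eq:energy} gives
\[
E(t)\le1+\sup|\partial_t\log A_0|\int_1^tE\dd t'+KC(K)\,|z(Y)|^2+o(1).
\]
The coefficient of the integral does not depend on $K$. Gronwall's inequality and rescaling give \eqref{eq:rest}.
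\end{proof}

We can now choose the parameters. Let $C_0$ exceed the constants of Lemmas~\ref{lem:S} and~\ref{lem:res} by at least $1$. Let $C_*$ be given by Lemma~\ref{lem:period}, with $k+1$ in place of $k$. Neither constant depends on $K$ or $\eps$. Fix $K$ such that
\[
\Lambda:=c_1e^{K\beta_0}\ge4\max\{C_0,C_*\},\qquad c_1e^{-K\beta_0}\le1 .
\]
This determines $C_1$ and $L$. By Lemma~\ref{lem:res}, \eqref{eq:hyp} holds for all small $\eps$. The datum $Y_*=(0,\phi_1(1,\cdot)/\eps)$ has $z(Y_*)=1+o(1)$ and $\|Y_*\|=1+o(1)$. Hence, for every $\mu\ge0$ and all small $\eps$, Proposition~\ref{prop:suff} applies with $k+1$ in place of $k$.

By \eqref{eq:euler}, the flows $\Phi_s$ define two-shock solutions of class $C^k$ on $(0,1]$. Outside a region that shrinks to the origin as $t\downarrow0$, they are all given by $\Phi^\pm$. These potentials are smooth up to $t=0$ for $m\ne0$, and $\Phi_m^\pm(0,m)\to0$ as $m\to0$. So the solutions have the same initial data, which are smooth for $x\ne0$. They are distinct, because an Eulerian solution determines its mass coordinate, hence $(V,u)$, and hence $\Phi_s$.

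Take $\mu=0$. Then $V$ and $u$ have degree $0$ in the reference flow. By the bounds in Proposition~\ref{prop:suff}, $\rho$, $1/\rho$ and $u$ are bounded uniformly in $s$. The solutions are admissible by the discussion following \eqref{eq:euler}. Theorem~\ref{thm:main} follows. \qed

\section{Proof of Theorem~\ref{thm:BV}}\label{sec:BV}

Let $\mu>0$, so that $u_0'<0$. The inflow is now expanding when followed backward in time. We show that it remains classical for all $t<0$. Write $\langle t\rangle=1+|t|$.

\begin{lem}[Backward continuation]\label{lem:back}
Let $\mu>0$ and $K$ be given. For small $\eps$, the outer solutions of Lemma~\ref{lem:ref} extend smoothly, with the same degrees, to $\{t\le0,\ m\ne0\}$. For $1\le|m|\le\lambda^b$, $t\le0$ and $j\le k+1$, they satisfy
\begin{equation}\label{eq:back}
V\ge C^{-1}\langle t\rangle,\qquad|\partial_m^jV|\le C\langle t\rangle,\qquad|\partial_m^ju|\le C,
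\end{equation}
where $C$ may depend on $\eps$.
\end{lem}

\begin{proof}
For $|m|$ near $[1,\lambda^b]$ and $t\le0$, we have $V^0\asymp\langle t\rangle$, and all $m$-derivatives of $V^0$ are $O(\langle t\rangle)$. As long as $V\asymp\langle t\rangle$, the characteristic speeds in \eqref{eq:outer} are $O(\langle t\rangle^{-1-\theta})$, which is integrable. So around any given $y$ we can take an interval that shrinks faster than these speeds as $t$ decreases, and whose length stays between two fixed positive constants. On this interval, with $n=k+3$, let
\[
E_n^2=\sum_{j\le n}\int\bigl(g\,|\partial_y^j\tilde V|^2+|\partial_y^j\tilde u|^2\bigr)\dd y .
\]
By the proof of Lemma~\ref{lem:ref}, $E_n(0)=O(1)$.

Suppose that $E_n\le\eps^{-1/2}$ on $[t,0]$. Integrating the first equation of \eqref{eq:outer} gives $\eps\|\tilde V\|_{W^{1,\infty}}=O(\eps^{1/2}\langle t\rangle)$. Hence $V\asymp\langle t\rangle$ and $|g_y|\le Cg$. Also $V_t=u_0'+\eps^\gamma\tilde u_y<0$. Thus $g_t>0$, which is the favorable sign for a backward energy estimate. By the Moser inequalities,
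\[
\|g\|_{H^n}\le C\langle t\rangle^{-\gamma-1}\bigl(1+\eps\langle t\rangle^{-1}\|\tilde V\|_{H^n}\bigr),
\]
and therefore, for $j\le n$,
\[
\bigl\|[\partial_y^j,g]\tilde V_y+\partial_y^j(gV^0_m)\bigr\|_{L^2}\le C\langle t\rangle^{-\gamma-1}\|\tilde V\|_{H^n}+C\langle t\rangle^{-\gamma}.
\]
Since $\|\tilde V\|_{H^n}\le C\langle t\rangle^{1+\theta}E_n$, the energy identity gives
\[
-E_n'\le C\langle t\rangle^{-1-\theta}E_n+C\langle t\rangle^{-\gamma},
\]
with $C$ independent of $\eps$. Both coefficients are integrable, so $E_n=O(1)$. For small $\eps$ this closes the bootstrap, and the solution exists for all $t\le0$. Sobolev embedding and the first equation of \eqref{eq:outer} give \eqref{eq:back}. The extension to all $m\ne0$ follows by scaling and uniqueness.
\end{proof}

Put $\gamma'=\min\{\gamma,3/2\}$, and choose $\mu>0$ so small that
\begin{equation}\label{eq:mu}
\min\Bigl\{\frac1\mu,\ \frac1{\theta\mu},\ \frac{\gamma'-1}{\theta\mu}\Bigr\}>k .
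\end{equation}
Take the solutions constructed at the end of Section~\ref{sec:proof}, with $\eps$ small enough for Lemma~\ref{lem:back}. Continue all of them to $t<0$ by that lemma.

\textbf{Regularity for $t<0$.}
Let $\varpi=1+|t||m|^{-1/b}$. By scaling, \eqref{eq:back} and the equation $u_t=-p_m$ give, for $t\le0$, $m\ne0$ and $j\le k$,
\begin{equation}\label{eq:conormal}
\begin{gathered}
V\asymp|m|^{-\mu/b}\varpi,\qquad|(m\partial_m)^jV|\le CV,\qquad|(m\partial_m)^ju|\le C|m|^a,\\
|(m\partial_m)^ju_t|\le C|m|^{a-1/b}\varpi^{-\gamma}.
\end{gathered}
\end{equation}
Note that $(1+\mu)/b=1-a$. So $V$ is integrable at $m=0$, and $x=\int_0^mV\dd m'$ satisfies $x_t=u$.

Let $t$ range over a compact subset of $(-\infty,0)$, and let $|m|\le1$. Then $V\asymp|m|^{a-1}$ and $|x|\asymp|m|^a$. Moreover $x\partial_x=(x/mV)\,m\partial_m$, where the factor $x/mV$ is bounded together with its first $k$ derivatives $(m\partial_m)^j$. We also have
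\[
x-tu=x(0,m)+\int_t^0t'\,u_t(t',m)\dd t'.
\]
Here $x(0,m)=O(|m|^{a+1/b})$. Since $\varpi^{-\gamma}\le(|m|^{1/b}/|t'|)^{\gamma'}$, the integral is $O(|m|^{a+(\gamma'-1)/b})$. The same bounds hold after applying $(m\partial_m)^j$. As $ab=\theta\mu$, we obtain for $j\le k$
\begin{gather*}
|(x\partial_x)^j\rho|\le C|x|^{\frac{1+\mu}{\theta\mu}},\qquad|(x\partial_x)^j\rho^\theta|\le C|x|^{\frac{1+\mu}{\mu}},\\
|(x\partial_x)^j(u-x/t)|\le C|x|^{1+\frac{\gamma'-1}{\theta\mu}}.
\end{gather*}
By \eqref{eq:mu}, the $x$-derivatives of $\rho,\rho^\theta,u$ up to order $k$ extend continuously to $x=0$. The equations express the time derivatives as polynomials in these. So the solution is $C^k$ for $t<0$, and its density vanishes only at $x=0$. For each weak entropy pair, the entropy equality holds for $x\ne0$, and it extends across $x=0$ because the pair is continuous.

\textbf{Total variation.}
For $t\le0$, and in the outer regions for $0<t\le1$, we have
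\[
|\rho_m|\le C|m|^{\mu/b-1},\qquad|u_m|\le C|m|^{a-1}.
\]
This follows from \eqref{eq:conormal} in the first case and from scaling in the second. Both bounds are integrable at $m=0$. The region between the shocks has length $O(t^b)$ in $m$. There Proposition~\ref{prop:suff} gives $|\rho_m|\le Ct^{\mu-b}$ and $|u_m|\le Ct^{\theta\mu-b}$. The two jumps are bounded. Hence the total variation on bounded $x$-intervals is bounded uniformly for $|t|\le1$.

\textbf{Localization.}
Modify the common state at $t=0$ for $|x|\ge2$, so that it remains smooth with positive density there and is constant near $\pm\infty$. For some small $\tau=\lambda^{-n}$, the modified state generates a smooth solution on $\{|t|\le\tau,\ |x|\ge1\}$. By finite propagation speed, this solution is constant near $\pm\infty$ and agrees with the reference flow near $|x|=1$.

Rescale each $\Phi_s$ exactly $n$ times. This does not change the solutions for $t\le0$ or ahead of the shocks, and they are now pairwise distinct on $(0,\tau]$. For large $n$ their shocks stay in $|x|<1/2$. Glue them to the exterior solution at $|x|=1$. The resulting solutions on $[-\tau,\tau]\times\R$ are bounded and admissible, and they have uniformly bounded variation. The change of variables $(t,x)\mapsto(1+t/\tau,\,x/\tau)$ gives Theorem~\ref{thm:BV}. \qed

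\begin{rem}
The proof needs an asymmetric inflow. If $\kappa=0$, the core does not accelerate, its pressure is uniform, and $\omega_j=j\pi/\ell$. Then (i) and (ii) of Lemma~\ref{lem:nonres} both fail: a modulation of frequency $2\omega_1$ focuses the characteristics and couples the lowest mode to all the odd ones. For $\kappa>0$, the acceleration stratifies the core and removes both resonances.
\end{rem}

\begin{rem}[Order of the parameters]
The parameters are chosen in the order $\mu,\kappa,K,\eps,\delta$. Over one period, one component of the lowest mode is multiplied by about $c_1e^{K\beta_0}$. Once $\eps$ is small, the factors $C_0$ and $C_*$, which govern the other modes and the highest derivatives, do not depend on $K$. A large $K$ therefore makes the lowest mode dominant, whatever the losses at the shocks and under rescaling. The remaining constants may be large in terms of $\eps$. They affect only the choice of $L'$ and $\delta$ in Proposition~\ref{prop:suff}.
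\end{rem}

\end{document}
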